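\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}
\newtheorem{question}[proposition]{Question}

\newcommand{\bulsubsection}[1]{\subsection*{$\bullet$\quad #1}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\coNP}{\mathrm{coNP}}
\DeclareMathOperator{\qdeg}{qdeg}
\DeclareMathOperator{\rk}{rk}

\title{Divisibility of Lee's class and the hardness of the slice genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Rasmussen's invariant $s$ of a knot is determined by the divisibility $k_c(D)$ of Lee's class of any diagram $D$. We compute $k_c(D)$ exactly for a family of diagrams built from plane graphs. It is the smallest rank of a graph obtained by making one choice at each negative crossing. For the knots in this family, $s/2$ equals both the smooth slice genus and the ribbon genus, and the independence number of any planar graph can be read off from their common value. It follows that computing the smooth slice genus of a knot in $S^3$ is $\NP$-hard. It also follows that deciding whether $s \leq 0$ is both $\NP$-hard and $\coNP$-hard, over every field.
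\end{abstract}

\tableofcontents

\section{Introduction}

How difficult is it to find the genus of a knot from a diagram? For the Seifert genus in $S^3$, the problem of deciding whether $g(K) \leq g$ lies in $\NP$ by Agol, Hass and Thurston \cite{AHT}, and in $\coNP$ by Lackenby \cite{Lackenby}. So it is not $\NP$-hard unless $\NP = \coNP$. For the smooth slice genus $g_*$, no algorithm is known at all. Lower bounds on complexity have been found for links: de Mesmay, Rieck, Sedgwick and Tancer \cite{DRST} proved $\NP$-hardness for the unlinking number and the 4-ball Euler characteristic, and Koenig and Tsvietkova \cite{KT} independently treated the unlinking number. Their reductions use an unbounded number of components, and leave open the case of knots.

The same question can be asked for Rasmussen's lower bound $s/2 \leq g_*$ \cite{Rasmussen}, which comes from Lee's deformation \cite{Lee} of Khovanov homology \cite{Khovanov}. This invariant is computable, and there are algorithms that work well in practice \cite{BN07, Schuetz}. Khovanov homology as a whole is hard to compute, because the Jones polynomial is \cite{JVW}. But this says nothing about $s$. Indeed the Jones polynomial is hard already for alternating links, while $s$ of an alternating knot is given by the signature. We know of no earlier hardness result for $s$, or for the slice genus of knots.

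\medskip

In this paper we prove that both are $\NP$-hard. Our starting point is the description of $s$ given by Sano \cite{Sano}. Let $c$ be a non-zero, non-invertible element of an integral domain $R$. For a link diagram $D$, Sano considers the largest power $c^{k_c(D)}$ that divides Lee's class modulo torsion, and shows that
\[
    \bar{s}_c = 2k_c(D) + w(D) - r(D) + 1
\]
is a link invariant. Here $w$ is the writhe and $r$ counts the Seifert circles. For knots and $(R, c) = (F[h], h)$ it is Rasmussen's invariant. Since $w$ and $r$ are visible in the diagram, all of the difficulty of $s$ lies in $k_c$. It vanishes for positive diagrams. What does it count when there are negative crossings?

We answer this for \textit{switch diagrams} (Definition \ref{def:switch}). In such a diagram each negative crossing is attached to a Seifert circle of its own, called a \textit{switch}, whose other crossings are positive. Choosing one positive crossing at every switch produces a graph, and we write $\rho(G)$ for the least rank of these graphs, where $G$ is the signed Seifert graph. Let $g_r$ denote the ribbon genus.

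\begin{maintheorem} \label{thm:formula}
    Let $D$ be a switch diagram with signed Seifert graph $G$. For every $(R, c)$,
    \[
        k_c(D) = \rho(G).
    \]
    If $D$ represents a knot $K$, then for every field $F$,
    \[
        s(K; F) = 2g_*(K) = 2g_r(K) = 2\rho(G) + w(D) - r(D) + 1.
    \]
\end{maintheorem}

One inequality comes from a surface, and needs only the best choice. The other comes from a model of the chain complex in which all of the exponentially many choices appear at once.

The choices interact strongly enough to encode a hard problem. Let $\iota(\Gamma)$ be the independence number of a graph $\Gamma$, i.e.\ the largest size of a set of pairwise non-adjacent vertices.

\begin{maintheorem} \label{thm:reduction}
    Given a planar graph $\Gamma$ with $m$ edges, one can construct in polynomial time an integer $b$ and a diagram of a knot $K$ with at most $25m$ crossings, such that for every field $F$,
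    \[
        s(K; F)/2 = g_*(K) = g_r(K) = b - \iota(\Gamma).
    \]
\end{maintheorem}

Thus we obtain the main result.

\begin{maintheorem} \label{thm:genus}
    Let $\nu$ be one of $g_*$, $g_r$ and $s(-; F)/2$. More generally, let $\nu$ be any knot invariant with $s(-; F)/2 \leq \nu \leq g_r$ for some field $F$. Denote by $n$ the number of crossings of the input diagram.
    \begin{enumerate}
        \item Given a diagram of a knot $K$ and an integer $g$, it is $\NP$-hard to decide whether $\nu(K) \leq g$.
        \item For any fixed $\varepsilon > 0$, no polynomial-time algorithm finds $\nu(K)$ up to an additive error $n^{1 - \varepsilon}$, unless $\mathrm{P} = \NP$.
        \item No algorithm computes $\nu(K)$ in time $2^{o(\sqrt{n})}$, unless the Exponential Time Hypothesis fails.
    \end{enumerate}
\end{maintheorem}

For Rasmussen's invariant the hardness goes in both directions.

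\begin{maintheorem} \label{thm:s}
    Fix a field $F$. Given a diagram of a knot $K$, deciding whether $s(K; F) \leq 0$ is both $\NP$-hard and $\coNP$-hard.
\end{maintheorem}

In these theorems the genus is allowed to grow with the input. We do not prove that recognizing slice knots is hard.

\medskip

The divisibility of Lee's class was also studied by Collari \cite{Collari}, and Kim and Sano \cite{KimSano} compute it through tangle decompositions. Bounds for $s$ in terms of the signed Seifert graph, and better representatives of Lee's class, are due to Kawamura \cite{Kawamura}, Lobb \cite{Lobb} and Abe \cite{Abe}. Diagrams with one negative crossing were treated by Tagami \cite{Tagami}. A different optimization problem on Seifert graphs appears in the work of Murasugi and Przytycki \cite{MP} on the braid index. Our simplification of the chain complex is an instance of Bar-Natan's method \cite{BN07}.

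\subsection*{Outline}

Section 2 collects what we need about Lee's class. In Section 3 we define switch diagrams and prove Theorem \ref{thm:formula}. In Section 4 we turn planar graphs into switch diagrams and prove Theorems \ref{thm:reduction}, \ref{thm:genus} and \ref{thm:s}. Section 5 contains some consequences and questions.

\subsection*{Conventions}

Links are oriented, and surfaces are smooth and oriented. The ribbon genus $g_r(K)$ is the least genus of a surface in $B^4$ with boundary $K$ on which the radial function is Morse without interior local maxima. We have $g_* \leq g_r$, and $g_r$ is subadditive under connected sum. Graphs are finite, and may have loops and multiple edges, except that the graphs called $\Gamma$ are simple. The \textit{rank} $\rk H$ of a graph $H$ is its number of vertices minus its number of components. Hardness of decision problems refers to polynomial-time many-one reductions.

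\section{Lee's class and its divisibility}

\subsection{The chain complex}

We use Bar-Natan's version of Khovanov homology \cite{BN05, Khovanov2}. It is built from the Frobenius algebra $A = \ZZ[h][X]/(X^2 - hX)$ over $\ZZ[h]$, with
\begin{gather*}
    \epsilon(1) = 0, \qquad \epsilon(X) = 1, \\
    \Delta(1) = X \otimes 1 + 1 \otimes X - h \, 1 \otimes 1, \qquad \Delta(X) = X \otimes X.
\end{gather*}

Let $D$ be a link diagram. We describe a state by the set $S$ of crossings at which it differs from the oriented resolution. Let $r(S)$ be its number of circles, so that $r(\emptyset) = r(D)$. Its homological degree is
\[
    i(S) = \#\{\text{positive crossings in } S\} - \#\{\text{negative crossings in } S\}.
\]
An \textit{enhanced state} is a state with each circle labeled by $1$ or $X$. The enhanced states form a basis of the complex $C(D)$ over $\ZZ[h]$. If $x$ is an enhanced state on $S$ with $p$ labels equal to $X$, then
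\begin{equation} \label{eq:qdeg}
    \qdeg(x) = w(D) + i(S) + r(S) - 2p.
\end{equation}
With $\qdeg(h) = -2$, the differential has bidegree $(1, 0)$.

\textit{Lee's cycle} $\alpha(D)$ is obtained by labeling the Seifert circles with $X$ and $X - h$, according to a standard rule under which the two circles at any crossing get different labels (see \cite[Section 2.2]{Sano}). Exchanging the two labels gives a second cycle $\beta(D)$. Both are homogeneous of bidegree $(0, w(D) - r(D))$.

We will simplify $C(D)$ using the following three facts from \cite{BN05, BN07}. They hold in the graded category of dotted cobordisms for $A$.
\begin{itemize}
    \item \textit{Locality.} A tangle diagram has a complex whose objects are its resolutions. If the crossings of $D$ lie in disjoint disks, then $C(D)$ is obtained by taking the planar tensor product of the complexes of these tangles and applying the TQFT. Replacing a factor by a homotopy equivalent complex preserves the bigraded homotopy type.
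    \item \textit{Delooping.} An object with a closed circle is the direct sum of two copies of the object without it, corresponding to the labels $1$ and $X$. The projection to the summand labeled $X$ caps off the circle with a disk.
    \item \textit{Cancellation.} If a component of the differential is an isomorphism between two summands, then the complex is homotopy equivalent to one in which these two summands are deleted. The other summands and their degrees stay the same.
\end{itemize}

\subsection{The invariants $k_c$ and $s$}

Let $R$ be an integral domain and $c \in R$ be non-zero and non-invertible. Let $H_c(D; R)$ be the homology of $C(D) \otimes R$, where $h$ acts on $R$ as $c$, and let $H_c(D; R)_f$ be its quotient by torsion. Following \cite{Sano}, put
\[
    k_c(D) = \max \{\ k \geq 0 \mid [\alpha(D)] \in c^k H_c(D; R)_f \ \}.
\]

\begin{proposition}[{\cite[Section 3]{Sano}}] \label{prop:sano}
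    \ 
    \begin{enumerate}
        \item $2k_c(D) + w(D) - r(D) + 1$ depends only on the link represented by $D$.
        \item If $D$ has no negative crossings, then $k_c(D) = 0$.
        \item If $D'$ is obtained from $D$ by the oriented resolution of a positive crossing, then $k_c(D) \leq k_c(D')$.
    \end{enumerate}
\end{proposition}

Now let $D$ be a diagram of a knot $K$, and let $F$ be a field of any characteristic. Setting $h = 1$ gives a complex over $F$. It is filtered: level $j$ is spanned by the enhanced states of q-degree at least $j$. Its homology has the basis $[\alpha(D)], [\beta(D)]$. Rasmussen's invariant is defined by
\begin{equation} \label{eq:s}
    s(K; F) - 1 = \max \{\ j \mid \text{every homology class is represented in level } j \ \}.
\end{equation}

\begin{proposition}[{\cite{Rasmussen}, and \cite{MTV, LS} for general $F$}] \label{prop:ras}
    The invariant $s(-; F)$ takes even values, is additive under connected sum, and changes sign under mirroring. It equals $2$ on the right-handed trefoil, and satisfies $|s(K; F)| \leq 2g_*(K)$.
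\end{proposition}

\section{$k_c(D)$ for switch diagrams}

\subsection{Definitions and examples}

\begin{definition} \label{def:switch}
    A \textit{switch graph} is a connected plane bipartite graph $G$, with vertex classes $T$ and $Z$ and a sign on each edge, such that every vertex of $Z$ meets exactly one negative edge and at least one positive edge. We call the vertices of $T$ \textit{terminals} and those of $Z$ \textit{switches}.

    Replace each vertex of $G$ by a disk, and each edge by a band with a half twist. The resulting surface is orientable, because $G$ is bipartite. Choose the half twists so that the crossing of the oriented boundary at each edge has the sign of that edge. This boundary is the \textit{switch diagram} $D(G)$.
\end{definition}

In the rest of this section we fix $G$, and write $D = D(G)$, $w = w(D)$ and $r = r(D)$. The Seifert circles of $D$ bound the vertex disks, so $r = |T| + |Z|$. We identify crossings with edges. There are exactly $|Z|$ negative ones.

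\begin{definition}
    A \textit{partial selection} $\pi$ consists of a subset $Z_\pi \subset Z$ and a choice of one positive edge at each $z \in Z_\pi$. It is a \textit{selection} if $Z_\pi = Z$.

    Let $H_\pi$ be the graph with vertex set $T$ and one edge for each $z \in Z_\pi$. This edge joins the terminal on the negative edge at $z$ to the terminal on the chosen edge at $z$. Define
    \[
        \rho(G) = \min \{\ \rk H_\pi \mid \pi \text{ is a selection} \ \}.
    \]
\end{definition}

A partial selection can be completed to a selection, and each new edge raises the rank by at most one. Hence
\begin{equation} \label{eq:partial}
    \rk H_\pi + |Z \setminus Z_\pi| \geq \rho(G)
\end{equation}
for every partial selection $\pi$.

\begin{example}
    Take terminals $v, u_1, \ldots, u_m$ and switches $z_1, \ldots, z_m$, where $m \geq 3$. Join $z_i$ to $v$ by a negative edge, and to $u_i$ and $u_{i+1}$ by positive edges, with indices modulo $m$. Every edge of $H_\pi$ starts at $v$, so $\rk H_\pi$ is the number of distinct $u_i$ that are used. Thus $\rho(G)$ is the size of a smallest vertex cover of the $m$-cycle, which is $\lceil m/2 \rceil$.
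\end{example}

For a partial selection $\pi$, let $S_\pi$ be the state consisting of the negative edge and the chosen edge at each $z \in Z_\pi$. It has homological degree $0$.

\begin{lemma} \label{lem:circles}
    $r(S_\pi) = r - 2 \rk H_\pi$.
\end{lemma}

\begin{proof}
    At a crossing of $D$, the oriented resolution removes the band, and the other resolution replaces it by a flat band. So the circles of $S_\pi$ bound a regular neighbourhood of the plane graph with all the vertices of $G$ and the edge set $S_\pi$. This graph is a subdivision of $H_\pi$, together with $|Z \setminus Z_\pi|$ isolated vertices.

    For a plane graph, the number of such boundary circles is the number of components plus the first Betti number. For $H_\pi$ this is
    \[
        (|T| - \rk H_\pi) + (|Z_\pi| - \rk H_\pi).
    \]
    Adding $|Z \setminus Z_\pi|$ gives the result.
\end{proof}

\subsection{Dividing Lee's class}

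\begin{proposition} \label{prop:model}
    $C(D)$ is homotopy equivalent, by maps preserving the bidegree, to a complex $C'$ of free $\ZZ[h]$-modules with the following properties.
    \begin{enumerate}
        \item $C'$ is zero in negative homological degrees.
        \item In homological degree $0$, it has a homogeneous basis whose elements all have q-degree at least $w - r + 2\rho(G)$.
    \end{enumerate}
\end{proposition}

\begin{proof}
    For each switch $z$, take a disk $B_z$ in the plane that contains the vertex disk of $z$ and the twisted parts of the bands attached to it. These disks can be chosen disjoint, and every crossing lies in exactly one of them. We first simplify the complex of the tangle $D \cap B_z$.

    A resolution of this tangle is a pair $(\delta, J)$. Here $\delta \in \{0, 1\}$ is $1$ if the negative edge at $z$ belongs to the state, and $J$ is the set of positive edges at $z$ that belong to the state. Its homological degree is $|J| - \delta$. So the lowest degree is $-1$, and it contains only $(1, \emptyset)$. Degree $0$ contains $(0, \emptyset)$, and $(1, \{e\})$ for each positive edge $e$ at $z$.

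    The resolution $(0, \emptyset)$ consists of the Seifert circle of $z$ and a system of arcs $O$, one arc for each edge at $z$. In $(1, \emptyset)$ the circle is merged into one of the arcs, so this resolution is isotopic to $O$. The component
    \[
        (1, \emptyset) \longrightarrow (0, \emptyset)
    \]
    of the differential is, up to sign, the saddle that splits off the circle. Deloop the circle. Composing the saddle with the projection to the summand labeled $X$ caps off the circle just created, and gives the identity cobordism of $O$. We can therefore cancel $(1, \emptyset)$ against this summand.

    The new complex of the tangle has no terms in negative degrees. Its terms in degree $0$ are
    \begin{itemize}
        \item[(i)] $(0, \emptyset)$, with the circle of $z$ labeled $1$, and
        \item[(ii)] $(1, \{e\})$, for each positive edge $e$ at $z$.
    \end{itemize}

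    Do this at every switch, and let $C'$ be the complex given by locality. The first property is clear. Since no factor has terms of negative degree, a term of total degree $0$ has type (i) or (ii) at every switch. So a basis of $C'$ in degree $0$ is given, with the original q-degrees, by the enhanced states $x$ of the following form. The underlying state is $S_\pi$ for a partial selection $\pi$, and the circle of each switch outside $Z_\pi$ is labeled $1$.

    Such an $x$ has at most $r(S_\pi) - |Z \setminus Z_\pi|$ labels equal to $X$. By \eqref{eq:qdeg}, Lemma \ref{lem:circles} and \eqref{eq:partial},
    \begin{align*}
        \qdeg(x)
            &\geq w - r(S_\pi) + 2|Z \setminus Z_\pi| \\
            &= w - r + 2(\rk H_\pi + |Z \setminus Z_\pi|) \\
            &\geq w - r + 2\rho(G). \qedhere
    \end{align*}
\end{proof}

\begin{corollary} \label{cor:divide}
    Each of $\alpha(D)$ and $\beta(D)$ is homologous in $C(D)$ to $h^{\rho(G)}$ times a homogeneous cycle of bidegree $(0, w - r + 2\rho(G))$.
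\end{corollary}

\begin{proof}
    Let $f: C(D) \rightarrow C'$ and $f': C' \rightarrow C(D)$ be inverse homotopy equivalences as in Proposition \ref{prop:model}. The cycle $f(\alpha(D))$ has q-degree $w - r$. So the coefficient of a basis element $x$ in it is an integer multiple of $h^k$, where
    \[
        2k = \qdeg(x) - (w - r) \geq 2\rho(G).
    \]
    Hence $f(\alpha(D)) = h^{\rho(G)} \xi$ for a homogeneous chain $\xi$. As $C'$ is free over $\ZZ[h]$, the equation $h^{\rho(G)} d\xi = 0$ forces $d\xi = 0$. Now $\alpha(D)$ is homologous to $h^{\rho(G)} f'(\xi)$. The same argument applies to $\beta(D)$.
\end{proof}

\subsection{Surfaces from selections}

\begin{proposition} \label{prop:surface}
    Let $\pi$ be a selection. Let $D_\pi$ be obtained from $D$ by the oriented resolution of all positive crossings not chosen by $\pi$.
    \begin{enumerate}
        \item $D_\pi$ represents the unlink with $r - 2\rk H_\pi$ components.
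        \item $k_c(D) \leq \rk H_\pi$.
        \item If $D$ represents a knot $K$, then $2g_r(K) \leq 2\rk H_\pi + w - r + 1$.
    \end{enumerate}
\end{proposition}

\begin{proof}
    In $D_\pi$, the disk of each switch has two bands left, with opposite signs. Together they form one band with two half twists of opposite handedness, which a second Reidemeister move removes. After these moves we see the circles of the state $S_\pi$. So the first statement follows from Lemma \ref{lem:circles}.

    The diagram $D_\pi$ has writhe $0$ and $r$ Seifert circles. Compare it with the crossingless diagram of the same unlink. The first two parts of Proposition \ref{prop:sano} give
    \[
        2k_c(D_\pi) - r + 1 = -(r - 2\rk H_\pi) + 1.
    \]
    Thus $k_c(D_\pi) = \rk H_\pi$, and the third part of Proposition \ref{prop:sano} gives the second statement.

    The number of resolved crossings is the number of positive edges minus $|Z|$, which is $w$. Each resolution is realized by one oriented saddle. Capping off the unlink with disks, we obtain a surface in $B^4$ with boundary $K$, without local maxima, and with
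    \[
        \chi = r - 2\rk H_\pi - w.
    \]
    It has no closed components and its boundary is a knot, so it is connected. Its genus is $(1 - \chi)/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:formula}]
    Substituting $h = c$ in Corollary \ref{cor:divide} gives $k_c(D) \geq \rho(G)$. Proposition \ref{prop:surface}, applied to a selection of least rank, gives the opposite inequality.

    Suppose $D$ represents a knot $K$, and substitute $h = 1$ instead. A homogeneous chain of q-degree $j$ becomes a chain in filtration level $j$. So by Corollary \ref{cor:divide}, both $[\alpha(D)]$ and $[\beta(D)]$ are represented in level $w - r + 2\rho(G)$. They span the homology. Combining \eqref{eq:s} with Propositions \ref{prop:ras} and \ref{prop:surface}, we obtain
    \begin{align*}
        2\rho(G) + w - r + 1
            &\leq s(K; F) \leq 2g_*(K) \\
            &\leq 2g_r(K) \leq 2\rho(G) + w - r + 1. \qedhere
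    \end{align*}
\end{proof}

\section{Hardness of $g_*$ and $s$}

\subsection{From planar graphs to switch graphs}

Let $H$ be a connected plane graph without loops. A \textit{corner} of $H$ is a vertex $a$ together with two edges that are consecutive in the cyclic order at $a$. Suppose we are given a set of corners such that every edge of $H$ belongs to exactly one of them.

At a corner with edges $aa'$ and $aa''$, merge short initial segments of the two edges into a single segment $az$. Declare $az$ negative, and $za'$ and $za''$ positive. This can be done in the plane, because the two edges are consecutive at $a$. Doing it at every given corner, we obtain a switch graph $G$. Its terminals are the vertices of $H$, and its switches are the new vertices $z$.

A selection $\pi$ for $G$ is the same as a choice of one edge from each corner, and $H_\pi$ is the spanning subgraph of $H$ formed by the chosen edges. We use this description from now on.

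\medskip

Let $\Gamma$ be a connected simple plane graph with $m$ edges, in which every vertex has degree at least $2$. We build $H$ and its corners as follows (Figure \ref{fig:wire}).

Replace each vertex $v$ by a small polygon $C_v$, with one vertex $v_e$ for each edge $e$ at $v$. Let $c_{v, e}$ be the side of $C_v$ that leaves $v_e$ in the counterclockwise direction.

Orient each edge $e$, say from $u$ to $v$. Along it place four vertices $t_0 = u_e$, $t_1$, $t_2$, $t_3 = v_e$. For $j = 1, 2, 3$, join $t_{j-1}$ to $t_j$ by a digon $A_j$, with left edge $x_j$ and right edge $y_j$. Looking along $e$, the side $c_{u, e}$ lies on the left and $c_{v, e}$ lies on the right. In the angle between $y_3$ and $c_{v, e}$, add one more vertex $t_4$, and join it to $t_3$ by a digon $A_4$. Its edge next to $y_3$ is called $y_4$, and its edge next to $c_{v, e}$ is called $x_4$. The five corners belonging to $e$ are
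\[
    \{c_{u, e}, x_1\}, \quad \{y_1, y_2\}, \quad \{x_2, x_3\}, \quad \{y_3, y_4\}, \quad \{x_4, c_{v, e}\},
\]
at the vertices $t_0, t_1, t_2, t_3, t_3$ respectively. Every edge of $H$ belongs to exactly one corner. Let $G(\Gamma)$ be the resulting switch graph.

\begin{figure}[ht]
    \centering
    \begin{tikzpicture}[scale=1.15]
        \coordinate (t0) at (0,0);
        \coordinate (t1) at (2,0);
        \coordinate (t2) at (4,0);
        \coordinate (t3) at (6,0);
        \coordinate (t4) at (5.55,-1.8);
        \draw (t0) to[bend left=30] node[above] {$x_1$} (t1);
        \draw (t0) to[bend right=30] node[below] {$y_1$} (t1);
        \draw (t1) to[bend left=30] node[above] {$x_2$} (t2);
        \draw (t1) to[bend right=30] node[below] {$y_2$} (t2);
        \draw (t2) to[bend left=30] node[above] {$x_3$} (t3);
        \draw (t2) to[bend right=30] node[below, pos=0.4] {$y_3$} (t3);
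        \draw (t3) to[bend right=20] node[left, pos=0.7] {$y_4$} (t4);
        \draw (t3) to[bend left=20] node[right, pos=0.7] {$x_4$} (t4);
        \draw (t0) -- node[right, pos=0.8] {$c_{u,e}$} (-0.7,1.3);
        \draw (t0) -- (-0.7,-1.3);
        \draw (t3) -- node[right, pos=0.7] {$c_{v,e}$} (6.9,-1.3);
        \draw (t3) -- (6.9,1.3);
        \node at (-1,0) {$C_u$};
        \node at (7.1,0) {$C_v$};
        \node at (1,0) {$A_1$};
        \node at (3,0) {$A_2$};
        \node at (5,0) {$A_3$};
        \foreach \p in {t0,t1,t2,t3,t4} \fill (\p) circle (1.6pt);
        \draw[very thick] (t0) ++(26:0.3) arc (26:118:0.3);
        \draw[very thick] (t1) ++(206:0.3) arc (206:334:0.3);
        \draw[very thick] (t2) ++(26:0.3) arc (26:154:0.3);
        \draw[very thick] (t3) ++(204:0.5) arc (204:241:0.5);
        \draw[very thick] (t3) ++(271:0.5) arc (271:305:0.5);
    \end{tikzpicture}
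    \caption{The part of $H$ that replaces an edge $e = uv$. The five corners are marked by thick arcs.}
    \label{fig:wire}
\end{figure}

The graph $H$ has $2m + 3m$ vertices and $5m$ corners. So $G(\Gamma)$ has $5m$ terminals, $5m$ switches, $10m$ positive edges and $5m$ negative edges.

\begin{proposition} \label{prop:rho}
    $\rho(G(\Gamma)) = 3m - \iota(\Gamma)$.
\end{proposition}

\begin{proof}
    Call the polygons $C_v$ and the digons $A_j$ \textit{cells}. They are cycles, and they partition the edges of $H$. Let $\Gamma^*$ be the graph whose vertices are the cells, with one edge for each corner, joining the two cells that the corner meets. The corners belonging to $e = uv$ form the path
    \[
        C_u, \ A_1, \ A_2, \ A_3, \ A_4, \ C_v.
    \]
    So $\Gamma^*$ is obtained from $\Gamma$ by inserting four vertices in every edge.

    Inserting two vertices in an edge raises the independence number by exactly one \cite{Poljak}. Indeed, an independent set of the old graph can be enlarged by one of the new vertices. Conversely, an independent set of the new graph contains at most one new vertex, and none if it contains both ends of the old edge. So it becomes independent in the old graph after deleting at most one vertex. Thus
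    \[
        \iota(\Gamma^*) = \iota(\Gamma) + 2m.
    \]

    For every selection $\pi$, the graph $H_\pi$ has $5m$ edges, and so $\rk H_\pi = 5m - b_1(H_\pi)$. It suffices to show that the largest value of $b_1(H_\pi)$ is $\iota(\Gamma^*)$.

    Take an independent set of $\iota(\Gamma^*)$ cells. No corner meets two of them, so some selection contains all their edges. These cells are edge-disjoint cycles, hence $b_1(H_\pi) \geq \iota(\Gamma^*)$ for this selection.

    Conversely, let $\pi$ be any selection. Suppose that for some edge $e$ of $\Gamma$, the graph $H_\pi$ contains an edge from each of $A_1$, $A_2$ and $A_3$. Change $\pi$ so that it chooses $y_1$ from $\{y_1, y_2\}$ and $x_3$ from $\{x_2, x_3\}$. The ends of $y_1$ were already adjacent in $H_\pi$, and so were the ends of $x_3$. Therefore the rank does not increase, and $b_1$ does not decrease. The new selection uses no edge of $A_2$, and the choices belonging to the other edges of $\Gamma$ are unchanged.

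    We may thus assume that for each edge $e$ of $\Gamma$, one of $A_1, A_2, A_3$ has no edge in $H_\pi$. Delete the edges of these digons from $H$. This separates the polygons from one another. What is left consists of cells glued at single vertices in a tree-like pattern, so its only cycles are the cells themselves. Hence $b_1(H_\pi)$ is the number of cells contained entirely in $H_\pi$. No corner meets two such cells, because $\pi$ chooses only one edge from each corner. It follows that $b_1(H_\pi) \leq \iota(\Gamma^*)$.
\end{proof}

\subsection{From links to knots}

The diagram $D(G(\Gamma))$ may have several components. We now join them without changing $\rho$.

\begin{lemma} \label{lem:knot}
    Let $G$ be a switch graph in which every switch has degree $3$, and suppose that $D(G)$ has $\ell$ components. Then one can find in polynomial time $\ell - 1$ distinct positive edges with the following property. Replacing each of them by two parallel positive edges gives a switch graph $G'$ such that $D(G')$ represents a knot and $\rho(G') = \rho(G)$.
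\end{lemma}

\begin{proof}
    Form a graph $\Lambda$ whose vertices are the components of the link, with one edge for each crossing, joining the components that meet there. It is connected, since $G$ is.

    The Seifert circle of a switch is made of three arcs $\lambda_1, \lambda_2, \lambda_3$ of the diagram. At each of its three crossings, the two adjacent arcs lie on the two different strands through that crossing. Number the arcs so that the negative crossing lies between $\lambda_1$ and $\lambda_2$. Then positive crossings join the components of both $\lambda_1$ and $\lambda_2$ to that of $\lambda_3$. So $\Lambda$ stays connected when the negative crossings are removed, and it has a spanning tree consisting of $\ell - 1$ positive crossings.

    Doubling an edge of $G$ changes the link by an oriented band move between the two strands at that crossing. Doubling the edges of the spanning tree therefore joins all the components into one. The graphs $H_\pi$ that occur for $G'$ are the same as those for $G$, so $\rho$ is unchanged.
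\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reduction}]
    First suppose that $\Gamma$ is connected and that all its degrees are at least $2$. Find a plane embedding, form $G = G(\Gamma)$, and let $G'$ and $\ell$ be as in Lemma \ref{lem:knot}. All this takes polynomial time. Let $K$ be the knot represented by $D = D(G')$. We have
    \[
        r(D) = 10m, \qquad w(D) = 5m + \ell - 1.
    \]
    Since $\ell - 1 \leq 10m$, the number of crossings is $15m + \ell - 1 \leq 25m$. By Theorem \ref{thm:formula} and Proposition \ref{prop:rho},
    \begin{align*}
        s(K; F) = 2g_*(K) = 2g_r(K)
            &= 2(3m - \iota(\Gamma)) + (5m + \ell - 1) - 10m + 1 \\
            &= m + \ell - 2\iota(\Gamma).
    \end{align*}
    So $b = (m + \ell)/2$ is an integer with the required property.

    Now let $\Gamma$ be any planar graph. As long as possible, delete an isolated vertex, or a vertex of degree $1$ together with its neighbour. Each step lowers $\iota$ by exactly one. Suppose this takes $t$ steps, and let $\Gamma_1, \ldots, \Gamma_p$ be the components of the remaining graph. The first case gives knots $K_j$ and integers $b_j$. Put
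    \[
        K = K_1 \# \cdots \# K_p, \qquad b = t + b_1 + \cdots + b_p,
    \]
    where $K$ is the unknot if $p = 0$. Since $s$ is additive and $g_r$ is subadditive,
    \[
        b - \iota(\Gamma) = s(K; F)/2 \leq g_*(K) \leq g_r(K) \leq \sum_j g_r(K_j) = b - \iota(\Gamma). \qedhere
    \]
\end{proof}

\subsection{Proofs of the hardness theorems}

We use two standard results. Given a planar graph $\Gamma$ and an integer $a$ between $0$ and its number of vertices, it is $\NP$-complete to decide whether $\iota(\Gamma) \geq a$ \cite{GJS}. Under the Exponential Time Hypothesis, this cannot be decided in time $2^{o(\sqrt{N})}$ for planar graphs with $N$ vertices \cite[Chapter 14]{Cygan}. Both results are usually stated for vertex covers, which are the complements of independent sets.

In the following, $K$ and $b$ are obtained from $\Gamma$ by Theorem \ref{thm:reduction}.

\begin{proof}[Proof of Theorem \ref{thm:genus}]
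    We have $\nu(K) = b - \iota(\Gamma)$. So $\iota(\Gamma) \geq a$ if and only if $\nu(K) \leq b - a$, which proves the first statement.

    A simple planar graph with $N$ vertices has at most $3N$ edges, so the diagram of $K$ has at most $75N$ crossings. This proves the third statement.

    For the second, we may assume that $\varepsilon < 1$ and that the diagram of $K$ has $n_0 \geq 1$ crossings. Let $K'$ be the connected sum of $t$ copies of $K$. Additivity of $s$ and subadditivity of $g_r$ give $\nu(K') = t\,\nu(K)$. The diagram of $K'$ has $tn_0$ crossings. If $t > (2n_0)^{1/\varepsilon}$, then $(tn_0)^{1 - \varepsilon} < t/2$. So an approximation of $\nu(K')$ with this error determines the integer $\nu(K)$, and hence $\iota(\Gamma)$. For fixed $\varepsilon$, we can take $t$ polynomial in $n_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:s}]
    Let $K'$ be the connected sum of $K$ with $|b - a|$ trefoils, which are left-handed if $b \geq a$ and right-handed otherwise. Its diagram has polynomial size, and
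    \[
        s(K'; F) = 2(b - \iota(\Gamma)) - 2(b - a) = 2(a - \iota(\Gamma)).
    \]
    This is at most $0$ exactly when $\iota(\Gamma) \geq a$, which gives $\NP$-hardness.

    Let $K''$ be the connected sum of the mirror image of $K'$ with a right-handed trefoil. Then
    \[
        s(K''; F) = 2(\iota(\Gamma) - a + 1).
    \]
    This is at most $0$ exactly when $\iota(\Gamma) < a$, which gives $\coNP$-hardness.
\end{proof}

\section{Further remarks and questions}

\bulsubsection{Diagrammatic bounds}

The inequality $s(K) \geq w(D) - r(D) + 1$ and its refinements in \cite{Kawamura, Lobb} can be evaluated in polynomial time. One might hope that some further refinement is always sharp, at least after the diagram is suitably changed. This cannot be done efficiently.

\begin{corollary}
    Assume $\NP \neq \coNP$. Let $\lambda$ be a polynomial-time computable function of knot diagrams such that $\lambda(D) \leq g_*(K)$ whenever $D$ represents $K$. Then for every polynomial $p$ there is a diagram $D$ of a knot $K$, with $n$ crossings, such that
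    \[
        \lambda(D') < s(K; F)/2
    \]
    for every diagram $D'$ obtained from $D$ by at most $p(n)$ Reidemeister moves.
\end{corollary}

\begin{proof}
    Suppose that this fails for some $p$. For the knots of Theorem \ref{thm:reduction}, we then have $\iota(\Gamma) < a$ if and only if some sequence of at most $p(n)$ moves leads to a diagram $D'$ with $\lambda(D') > b - a$. Such a sequence can be checked in polynomial time. So a $\coNP$-complete problem lies in $\NP$, a contradiction.
\end{proof}

\bulsubsection{Other invariants}

Theorem \ref{thm:genus} applies to the stable slice genus $\lim_t g_*(K^{\# t})/t$, which lies between $s/2$ and $g_r$. By Theorem \ref{thm:formula} and Proposition \ref{prop:rho}, computing $k_c$, and hence Sano's invariant $\bar{s}_c$, is $\NP$-hard for every $(R, c)$.

Our lower bound for the genus uses the homological grading of the Khovanov complex, and it is a smooth bound. So it does not answer the following questions.

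\begin{question}
    Does the Ozsv\'ath--Szab\'o invariant $\tau$ equal $g_*$ for all knots with a switch diagram? If so, computing $\tau$ is $\NP$-hard as well.
\end{question}

\begin{question}
    Is the smooth slice genus $\NP$-hard to compute for knots with trivial Alexander polynomial?
\end{question}

\bulsubsection{The exact complexity}

By Theorem \ref{thm:s}, the problem of deciding whether $s \leq 0$ lies in neither $\NP$ nor $\coNP$, unless these classes are equal.

\begin{question}
    Is this problem $\mathrm{PSPACE}$-hard?
\end{question}

\begin{question}
    Is it $\NP$-hard to distinguish ribbon knots from knots with $s \neq 0$?
\end{question}

\end{document}
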